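\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Pos}{\mathrm{Pos}^{\mathrm{spin}}}
\newcommand{\Om}{\Omega^{\mathrm{spin}}}
\newcommand{\Rel}{\mathrm{R}^{\mathrm{spin}}}
\newcommand{\Mod}{\mathcal M^+}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\title[Moduli of positive scalar curvature in dimension four]
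{Infinitely Many Components of the Moduli Space of Positive Scalar Curvature
Metrics in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C21; 53C27; 57R65; 58D27; 19K56; 03D35}

\begin{document}

\begin{abstract}
We prove that the moduli space of positive scalar curvature metrics on a closed
$4$-manifold can have infinitely many path components. An example is
$(S^1\times\RP^3)\#37(S^2\times S^2)$. The method is to realize classes of
Stolz's relative bordism group on one manifold, with a bound on the number of
stabilizations that does not depend on the reference map. It also gives, in
every dimension $\ge4$, a closed manifold on which no algorithm decides whether
two such metrics lie in the same component of the moduli space.
\end{abstract}

\maketitle

\section{Introduction}

Once a closed manifold $M$ is known to carry a metric of positive scalar
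curvature (psc), one wants to count the essentially different ones. Let
$\mathcal R^+(M)$ be the space of psc metrics and
$\Mod(M)=\mathcal R^+(M)/\mathrm{Diff}(M)$ the moduli space. The path components
of $\mathcal R^+(M)$ are open. Hence two metrics lie in the same path component
of $\Mod(M)$ exactly when one is isotopic, through psc metrics, to a pull-back
of the other.

For spin manifolds with a reference map to $B\Gamma$, the standard tools are the
exact sequence of Stolz \cite{Stolz} and the higher index of the Dirac operator:
\begin{equation}\label{stolz}
\begin{split}
\xymatrix@C=1.6em{
\Pos_{n+1}(B\Gamma)\ar[r]&\Om_{n+1}(B\Gamma)\ar[r]^-{j}\ar[dr]_{\alpha}&
\Rel_{n+1}(\Gamma)\ar[r]^-{\partial}\ar[d]^{\Ind}&
\Pos_n(B\Gamma)\ar[r]&\Om_n(B\Gamma)\\
&&K_{n+1}(C^*\Gamma).}
\end{split}
\end{equation}
Here $\Pos_n$ denotes bordism of closed psc spin manifolds, and $\Rel_{n+1}$
denotes bordism of compact spin manifolds with a psc metric on the boundary.

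In dimension three the moduli space is connected or empty, by Marques
\cite{Marques} and Bamler--Kleiner \cite{BK}. In each dimension $n\ge5$ there
are manifolds for which it has infinitely many components; see Kreck--Stolz
\cite{KS}, Botvinnik--Gilkey \cite{BG} and Mrowka--Ruberman--Saveliev
\cite{MRS}. This leaves the question:
\begin{center}
\emph{Is there a closed $4$-manifold $M$ for which $\pi_0\Mod(M)$ is infinite?}
\end{center}

Several results come close. Ruberman \cite{Ruberman} showed that
$\mathcal R^+(M^4)$ can have infinitely many components, and Auckly--Ruberman
\cite{AR} extended this to higher homotopy groups. These metrics are pull-backs
of one metric, so they coincide in the moduli space. Ruberman also found
non-orientable $4$-manifolds with disconnected moduli space. By \cite{MRS}, for
suitable spherical space forms $Y$ and every $N$ there is an $m$ such that the
moduli space of $(S^1\times Y)\#m(S^2\times S^2)$ has at least $N$ components.
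Kazaras--Ruberman--Saveliev \cite{KRS} and Piazza--Schick--Zenobi \cite{PSZ}
proved that $\Pos_4(B(\ZZ\times G))$ is infinite for non-trivial finite groups
$G$ (in \cite{KRS}, for space form groups). In these last constructions the
manifold grows with the number of metrics. To our knowledge the question has
remained open.

Our approach resembles that of Schick and Zenobi \cite{SZ}, whose classes and
detection argument we use for Theorem~\ref{thm:coker}. They obtain classes in
$\Rel_{n+1}(\Gamma)$ by comparing two reference spaces, in their case $M$ and
$B\Gamma$. They then turn these classes into metrics on $M$ itself, using
bordisms whose handles have codimension at least three. That step needs $n\ge5$.
For $n=4$ one arrives only at a stabilization of $M$. We write
\[
M_m=M\#m(S^2\times S^{n-2}).
\]

Our main observation is that $m$ can be taken to be the number of $2$-handles of
a cycle representing the class, \emph{whatever its reference map is}. So we keep
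one cycle, over an auxiliary reference space $B\Lambda$, and vary the map
$B\Lambda\to B\Gamma$. This answers the question.

\begin{Theorem}\label{thm:moduli}
Let $\Gamma$ be a finitely presented group. Suppose that an element $a\in\Gamma$
of finite order $p\ge2$ commutes with an element $b$ that is non-zero in
$H_1(\Gamma;\QQ)$.
\begin{enumerate}
\item There is a closed spin $4$-manifold with fundamental group $\Gamma$ whose
psc moduli space has infinitely many path components.
\item Suppose also that $\mathrm{Out}(\Gamma)$ is finite. Let $M$ be any closed
connected spin $4$-manifold with a psc metric and with $\pi_1(M)=\Gamma$. Then
$\pi_0\Mod(M_m)$ is infinite for all $m\ge m(p)$. The number $m(p)$ depends only
on $p$, and one can take $m(2)=37$.
\end{enumerate}
In both cases, infinitely many components are represented by metrics that are
pairwise distinct in $\Pos_4(B\Gamma)$.
\end{Theorem}

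Without torsion, the same bound applies to the classes used in \cite{SZ}, namely
those in the cokernel of the classifying map. Here the reference space is the
manifold itself, with the identity as reference map.

\begin{Theorem}\label{thm:coker}
Let $M$ be a closed connected spin $4$-manifold with a psc metric. Assume that
the assembly map $K_*(B\Gamma)\to K_*(C^*\Gamma)$ is rationally injective for
$\Gamma=\pi_1(M)$. Let $k\ge1$ be an integer with $k\le\dim H_5(B\Gamma;\QQ)$.
Then some $M_m$ carries psc metrics $g_\nu$, $\nu\in\ZZ^k$, that are pairwise
distinct in $\Pos_4(M_m)$. In particular, no two of them are concordant.
\end{Theorem}

Finally, the freedom to vary the reference map lets us encode a word problem in
the metrics on one manifold. For a real algebraic manifold $X\subset\RR^D$, call
a metric \emph{polynomial} if it is the restriction of a symmetric $2$-tensor
whose coefficients are rational polynomials. Such metrics are finite objects,
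and they are dense among all metrics.

\begin{Theorem}\label{thm:undecidable}
For every $n\ge4$ there is a closed real algebraic spin $n$-manifold $X$ for
which no algorithm decides whether two polynomial psc metrics lie in the same
path component of $\Mod(X)$.
\end{Theorem}

The bound $n\ge4$ is sharp by \cite{Marques,BK}. The use of undecidability in
the study of spaces of metrics is due to Nabutovsky and Weinberger \cite{NW}. We
know of no earlier result of this kind for psc metrics on a fixed manifold, in
any dimension.

The rest of the paper has three parts.
\begin{itemize}
\item Section~\ref{sec:detect} constructs the relative bordism classes and the
invariant that separates them.
\item Section~\ref{sec:realize} realizes these classes on a fixed manifold and
proves Theorems~\ref{thm:moduli} and~\ref{thm:coker}.
\item Section~\ref{sec:decide} proves Theorem~\ref{thm:undecidable}.
\end{itemize}

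\section{Using traces of the index to separate bordism classes}
\label{sec:detect}

Metrics on manifolds with boundary are products near the boundary. A cycle for
$\Rel_{n+1}(\Gamma)$ consists of a compact spin $(n+1)$-manifold $W$, a psc
metric $h$ on $\partial W$, and a map $W\to B\Gamma$. The top row of
\eqref{stolz} is exact in all dimensions, as is its analogue for any other
reference space. The definition of the bordism relation gives two rules:
\begin{itemize}
\item[(R1)] If $h$ extends to a psc metric on $W$, then $[W,h]=0$.
\item[(R2)] Cutting $W$ along a closed two-sided hypersurface in its interior,
and giving both copies of the hypersurface the same psc metric, does not change
$[W,h]$.
\end{itemize}
For psc metrics $g_0,g_1$ on a closed spin manifold $M$ over $B\Gamma$, put
$i(g_0,g_1)=[M\times[0,1],g_0\sqcup g_1]$. This difference is additive, it
vanishes on concordant metrics, and $\partial i(g_0,g_1)=[M,g_1]-[M,g_0]$.

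We use complex K-theory and maximal group $C^*$-algebras. We need the following
standard properties of the index \cite{Stolz,Bunke,PS14,Zeidler}. It is natural
for group homomorphisms. On closed manifolds it is the Rosenberg index $\alpha$,
the image of the K-homology class of the Dirac operator under assembly. If $Z$
is closed and spin, then $\Ind(y\times Z)=\Ind(y)\otimes\alpha(Z)$.

For a group $G$, let $\tr_{(2)}$ be the canonical trace on $C^*G$ and $\tr_1$ the
trace of the trivial representation. Set
\[
\tau=\tr_{(2)}-\tr_1\colon K_0(C^*G)\to\RR.
\]
This map is compatible with injective group homomorphisms. By Atiyah's
$L^2$-index theorem \cite{Atiyah}, it vanishes on Rosenberg indices of closed
manifolds.

The classes $\alpha(T^I)$ of the coordinate subtori of $T^d$ form a basis of
$K_*(C^*\ZZ^d)$, and
$K_*(C^*(G\times\ZZ^d))=K_*(C^*G)\otimes K_*(C^*\ZZ^d)$. Let
$\beta\colon K_{4+d}(C^*(G\times\ZZ^d))\to K_0(C^*G)$ take the coefficient of
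$\alpha(T^d)$, and define
\[
\sigma=\tau\circ\beta\circ\Ind\colon\Rel_{4+d}(G\times\ZZ^d)\to\RR.
\]
This invariant is not new. It is a version of the $L^2$-rho invariant of
\cite{PS07}, combined with circle factors as in \cite{PSZ}.

\begin{Lemma}\label{lem:sigma}
The homomorphism $\sigma$ is invariant under automorphisms of $G$, and
$\sigma(y\times T^d)=\tau(\Ind y)$ for $y\in\Rel_4(G)$. It vanishes on the image
of $j$, so $\sigma(x)$ depends only on $\partial x$.
\end{Lemma}

\begin{proof}
The first two claims follow from naturality and the product formula. The group
$\Om_{4+d}(BG\times T^d)$ is generated by products $Z\times T^I$, with $Z$ closed
over $BG$. On such a product, $\sigma$ is zero if $T^I\ne T^d$, and it is
$\tau(\alpha(Z))=0$ otherwise. The last claim follows from exactness of
\eqref{stolz}.
\end{proof}

\begin{Lemma}\label{lem:cycle}
For every $p\ge2$ there is a class $y_p\in\Rel_4(\ZZ/p)$, represented by a
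connected manifold $V_p$, such that $\rho_p:=\tau(\Ind y_p)\ne0$. One can choose
$V_2$ with a handle decomposition having $11$ handles of index one and $26$ of
index two, and such that $\partial V_2$ bounds a psc spin manifold.
\end{Lemma}

\begin{proof}
Let $L_p=S^3/(\ZZ/p)$ with $\ZZ/p\subset SU(2)$. Give it the round metric, the
classifying map of its universal covering, and the spin structure defined by
$SU(2)\subset\mathrm{Spin}(4)$. The group $\Om_3(B\ZZ/p)$ is finite. So for some
$q\ge1$, the union of $q$ copies of $L_p$ bounds a connected spin manifold $V_p$
over $B\ZZ/p$. Let $y_p$ be its class and $\widetilde V_p$ its $p$-fold covering.

We apply the Atiyah--Patodi--Singer theorem \cite{APS} to both manifolds. The
interior integrals cancel, and $\eta(S^3)=0$. The formula for the eta invariant
of a lens space \cite{Donnelly,BG} then gives
\[
\rho_p=\frac1p\ind(\widetilde V_p)-\ind(V_p)=\pm\frac q2\,\eta(L_p)
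=\pm\frac qp\sum_{l=1}^{p-1}\frac1{4\sin^2(\pi l/p)}
=\pm\frac{q(p^2-1)}{12p}\ne0.
\]

For $p=2$, remove small balls around the $16$ fixed points of $-1$ from $T^4$,
and let $V_2$ be the quotient by $-1$. It inherits an $SU(2)$-structure, and its
boundary consists of $16$ copies of $L_2$, up to an overall orientation.

To count handles, draw an arc through the four cone points of the sphere
$T^2/\pm1$. This gives a cell structure that lifts to one on $T^2$ with $4$
vertices, $6$ edges and $2$ faces. In the dual handle decomposition, $-1$
permutes the handles of index $0$ and $1$ freely. The product decomposition of
$T^4$ has $(4,24,52,48,16)$ handles of index $0,\dots,4$. Its $4$-handles are the
neighbourhoods of the fixed points, and all other handles are permuted freely.
So $V_2$ has $(2,12,26,24)$ handles. Cancelling one $0$-handle leaves
$(1,11,26,24)$.

Finally, $L_2$ is the spin boundary of the disc bundle $S^3\times_{S^1}D^2$
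given by the minimal resolution of $\CC^2/\pm1$. Give $D^2$ a non-negatively
curved rotationally symmetric metric that is a product near the boundary. By
O'Neill's formula the quotient metric has psc. On the boundary it is a Berger
metric with shortened circles, which is isotopic to the round metric through psc
Berger metrics.
\end{proof}

For a homomorphism $\xi\colon\Gamma\to\ZZ$ and $x\in\Rel_5(\Gamma)$, put
$\sigma_\xi(x)=\sigma((\id,\xi)_*x)$, where
$(\id,\xi)\colon\Gamma\to\Gamma\times\ZZ$. By Lemma~\ref{lem:sigma}, this number
depends only on $\partial x$, and
\begin{equation}\label{aut}
\sigma_\xi(\theta_*x)=\sigma_{\xi\circ\theta}(x)
\qquad\text{for }\theta\in\mathrm{Aut}(\Gamma).
\end{equation}

\begin{Lemma}\label{lem:wind}
Let $a\in\Gamma$ have order $p\ge2$ and commute with $b\in\Gamma$. For $k\in\ZZ$
define $\varphi_k\colon\ZZ/p\times\ZZ\to\Gamma$ by $\varphi_k(r,s)=a^rb^{ks}$,
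and put $x_k=(\varphi_k)_*(y_p\times S^1)$. Then
$\sigma_\xi(x_k)=k\,\xi(b)\,\rho_p$ for every $\xi\colon\Gamma\to\ZZ$.
\end{Lemma}

\begin{proof}
The homomorphism $(\id,\xi)\circ\varphi_k$ is the composite
\[
\ZZ/p\times\ZZ\xrightarrow{\ \id\times\lambda\ }\ZZ/p\times\ZZ^2
\xrightarrow{\ \mu\ }\Gamma\times\ZZ,
\]
where $\lambda(s)=(ks,k\xi(b)s)$ and $\mu(r,s,t)=(a^rb^s,t)$. Up to a universal
sign, $\alpha(S^1)\in K_1(C^*\ZZ)$ is the class of the generating unitary. Hence
$\lambda_*\alpha(S^1)=k\,e_1+k\xi(b)\,e_2$, where $e_1,e_2$ are the indices of
the two coordinate circles of $T^2$.

The class $\mu_*(\Ind y_p\otimes e_1)$ comes from $K_1(C^*\Gamma)$, so $\beta$
kills it. The class $\beta\mu_*(\Ind y_p\otimes e_2)$ is the image of $\Ind y_p$
under the injection $\ZZ/p\to\Gamma$, so $\tau$ takes the value $\rho_p$ on it.
\end{proof}

\section{Metrics on a fixed manifold}\label{sec:realize}

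We use the surgery theorem of Gromov and Lawson in its bordism form
\cite{GL,Gajer,Walsh}. Suppose that an $(n+1)$-dimensional bordism is built on
its incoming boundary, which may be empty, from handles of index at most $n-2$.
Then every psc metric on the incoming boundary extends to a psc metric on the
bordism. Following \cite{SZ}, we call such bordisms \emph{admissible}.

The next proposition takes the place of \cite[Proposition~3.1]{SZ}. Its handle
argument is classical. It is the one behind Markov's theorem on the recognition
of $4$-manifolds \cite{Markov}, and it belongs to the theory of stable
diffeomorphism \cite{Kreck}. What matters here is that the bound does not involve
$\Gamma$ or the reference map.

\begin{Proposition}\label{prop:realize}
Let $(M,g)$ be a closed connected psc spin manifold of dimension $n\ge4$, with
$\pi_1(M)=\Gamma$, and let $m\ge0$. There is a psc metric $\bar g$ on $M_m$ with
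the following property. Suppose that $x\in\Rel_{n+1}(\Gamma)$ is represented by
$(W,h)$, where $W$ is connected and has a handle decomposition with at most $m$
handles of index two. Then there is a psc metric $g_x$ on $M_m$ such that
\[
i(\bar g,g_x)=x\qquad\text{and}\qquad[M_m,g_x]=[M,g]+\partial x
\quad\text{in }\Pos_n(B\Gamma).
\]
\end{Proposition}

\begin{proof}
Let $T=(M\times[0,1])\,\natural\,m(S^2\times D^{n-1})$ be the bordism from $M$ to
$M_m$ obtained by attaching $m$ trivial $2$-handles. The spin structure and the
classifying map of $M$ extend uniquely to $T$, and we restrict them to $M_m$.
Since $2\le n-2$, the bordism $T$ is admissible. Extend $g$ over it, and let
$\bar g$ be the resulting metric on $M_m$.

We may assume that $W$ has one $0$-handle and exactly $m$ handles of index two.
For this, cancel surplus $0$-handles and introduce cancelling pairs of $2$- and
$3$-handles.

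\smallskip
\textbf{Reduction to a $2$-handlebody.} Let $H\subset W$ be the union of the
handles of index at most two, and let $N=\partial H$. Read from $\partial W$, the
remaining handles have index at most $n-2$. So $h$ extends over
$W\setminus\operatorname{int}H$ and gives a psc metric $h_N$ on $N$. By (R1) and
(R2), $x=[H,h_N]$. Let $\varphi\colon\pi_1(H)\to\Gamma$ be induced by the
reference map, and let $t_1,\dots,t_r$ be the generators of $\pi_1(H)$ given by
the $1$-handles.

\smallskip
\textbf{Construction of a bordism.} Join $M\times\{1\}$ to the $0$-handle of $H$
by a $1$-handle. This gives $U=(M\times[0,1])\,\natural\,H$, with outgoing
boundary $P=M\#N$. The reference maps extend to $U$ and induce
$(\id,\varphi)\colon\Gamma*\pi_1(H)\to\Gamma$.

Before the $2$-handles of $H$ are attached, the outgoing boundary is
$M\#r(S^1\times S^{n-1})$. In it, choose disjoint embedded circles
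$c_1,\dots,c_r$ as follows. The circle $c_l$ runs once over the $l$-th
$1$-handle of $H$, misses the other $1$-handles, and represents
$t_l\varphi(t_l)^{-1}$. By general position we may keep these circles away from
the attaching regions of the $2$-handles of $H$. They then lie in $P$.

Attach a $2$-handle to $U$ along each $c_l$, using the framing for which the spin
structure extends. Call the result $W_\varphi$. The reference map extends too,
because each $c_l$ is null-homotopic in $B\Gamma$.

\smallskip
\textbf{Diffeomorphism type.} The new $2$-handles cancel the $1$-handles of $H$.
So $W_\varphi$ is obtained from $M\times[0,1]$ by attaching $m$ handles of index
two. The reference map gives a left inverse to $\pi_1(M)\to\pi_1(W_\varphi)$, so
this homomorphism is injective. Hence the $m$ attaching circles are
null-homotopic in $M$.

In dimension $n\ge4$, homotopic links of circles are ambient isotopic. We may
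therefore assume that the attaching circles form a trivial link in a disc. Each
has two framings, and only the trivial one gives a spin manifold. Thus there is a
diffeomorphism $W_\varphi\cong T$ relative to $M$. It preserves spin structures
and reference maps, since on $T$ these are determined by their restrictions to
$M$.

\smallskip
\textbf{The metric.} We can also write $W_\varphi$ as the union of
$(M\times[0,1])\sqcup H$ with a bordism that starts at $M\sqcup N$ and consists of
one $1$-handle and the $r$ new $2$-handles. That bordism is admissible. Extend
$g\sqcup h_N$ over it, and let $g_x$ be the resulting metric on the outgoing
boundary, which we have identified with $M_m$. Applying (R1) and (R2) to the two
descriptions of $W_\varphi$, we get
\[
x=[H,h_N]=[W_\varphi,g\sqcup g_x]=[T,g\sqcup g_x]=i(\bar g,g_x).
\]
Since $[M_m,\bar g]=[M,g]$, the second formula follows by applying $\partial$.
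\end{proof}

We shall need one standard family of examples. A finite presentation of $\Gamma$
gives a spin $(n+1)$-manifold with fundamental group $\Gamma$, built from handles
of index at most two. For $n\ge4$ its boundary $M^\Gamma$ also has fundamental
group $\Gamma$. The surgery theorem gives $M^\Gamma$ a psc metric whose class in
$\Pos_n(B\Gamma)$ is zero.

\begin{proof}[Proof of Theorem~\ref{thm:moduli}]
Let $m(p)$ be the number of $2$-handles in a handle decomposition of
$V_p\times S^1$. By Lemma~\ref{lem:cycle}, the product decomposition gives
$m(2)=26+11=37$.

Let $(M,g)$ be a closed connected psc spin $4$-manifold with fundamental group
$\Gamma$, and let $m\ge m(p)$. All the classes $x_k$ of Lemma~\ref{lem:wind} are
represented by the same manifold $V_p\times S^1$. So
Proposition~\ref{prop:realize} gives psc metrics $g_k$, $k\ge1$, on the one
manifold $M_m$, with
\[
z_k:=[M_m,g_k]=[M,g]+\partial x_k.
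\]
Choose $\xi\colon\Gamma\to\ZZ$ with $\xi(b)\ne0$. If $z_k=z_l$, then
$0=\sigma_\xi(x_k-x_l)=(k-l)\xi(b)\rho_p$. So the classes $z_k$ are pairwise
distinct. It remains to show that each component of $\Mod(M_m)$ contains only
finitely many of the $g_k$. In what follows, a spin structure includes an
orientation. There are finitely many of them on $M_m$.

\smallskip
For (2), suppose that $g_l$ is isotopic to a pull-back of $g_k$. Then $z_l$ is
the class of $(M_m,g_k)$ for some spin structure and some map $M_m\to B\Gamma$
that is an isomorphism on $\pi_1$. The homotopy classes of such maps correspond
to the elements of $\mathrm{Out}(\Gamma)$. So for fixed $k$ there are finitely
many possibilities for $z_l$, and hence for $l$.

\smallskip
For (1), take $M=M^\Gamma$, so that $z_k=\partial x_k$. Consider the subgroups
\[
A_k=\{\sigma_\xi(x_k):\xi\in\mathrm{Hom}(\Gamma,\ZZ)\}=k\,e\,\rho_p\,\ZZ
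\subset\RR,
\]
where $e>0$ generates the group of all values $\xi(b)$. They are pairwise
distinct.

Suppose that infinitely many $g_k$ are isotopic to pull-backs $f_k^*g'$ of one
metric $g'$. There are then $k\ne l$ for which $f_k$ and $f_l$ push the chosen
spin structure forward to the same one. So $f=f_l^{-1}\circ f_k$ preserves the
spin structure, and $g_k$ is isotopic to $f^*g_l$. It follows that
$z_k=\theta_*z_l$ for some $\theta\in\mathrm{Aut}(\Gamma)$. By \eqref{aut} we get
$A_k=A_l$, a contradiction.
\end{proof}

The group $\ZZ\times G$ has only finitely many automorphisms when $G$ is finite.
So the manifolds considered in \cite{MRS} are covered.

\begin{Corollary}
Let $S^3/G$ be a spherical space form with $G\ne1$. For all sufficiently large
$m$, the psc moduli space of $(S^1\times S^3/G)\#m(S^2\times S^2)$ has infinitely
many path components. If $|G|$ is even, this holds for all $m\ge37$.
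\end{Corollary}

\begin{proof}[Proof of Theorem~\ref{thm:coker}]
Choose closed connected spin $5$-manifolds $Z_1,\dots,Z_k$ over $B\Gamma$ whose
classes $a_1,\dots,a_k\in H_5(B\Gamma;\QQ)$ are linearly independent. We first
represent all multiples of these classes with a bounded number of $2$-handles.

By Quinn \cite{Quinn}, every closed $5$-manifold $Z$ has an open book
decomposition, say with page $F$ and monodromy $f$. For $s\ge1$, let $Z^{(s)}$ be
the open book with page $F$ and monodromy $f^s$. It is a cyclic cover of $Z$
branched along the binding, so it maps to $Z$ with degree $s$.

If $Z$ is spin, so is $Z^{(s)}$. Indeed, the spin structure pulled back to the
complement of the binding extends over the binding when $s$ is odd. When $s$ is
even, it extends after twisting by the mod $2$ class of the fibration over $S^1$.
Moreover, $Z^{(s)}$ is a union of two copies of $F\times[0,1]$ along their
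boundary. So it has a handle decomposition whose number of handles does not
depend on $s$.

Now reverse orientations where needed and take connected sums. We find an $m$
such that, for every $\nu\in\ZZ^k$, the class $\sum_l\nu_la_l$ is represented by
a closed connected spin manifold $Z_\nu\to B\Gamma$ with at most $m$ handles of
index two. Proposition~\ref{prop:realize} gives psc metrics $g_\nu$ on $M_m$ with
$i(\bar g,g_\nu)=j[Z_\nu]$.

The detection argument is that of \cite{SZ}. Suppose that $g_\nu$ and $g_{\nu'}$
agree in $\Pos_4(M_m)$. By exactness of the Stolz sequence of $M_m$, their
difference comes from some $w\in\Om_5(M_m)$. Mapping to $B\Gamma$ by the
classifying map $u$, we obtain
\begin{equation}\label{kernel}
j\big([Z_{\nu'}]-[Z_\nu]-u_*w\big)=0.
\end{equation}
Apply $\Ind$. By the assumption on the assembly map, the class of
$[Z_{\nu'}]-[Z_\nu]-u_*w$ in $K_1(B\Gamma)\otimes\QQ$ is zero. Since
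$H_5(M_m;\QQ)=0$, the degree five part of its Chern character is
$\sum_l(\nu'_l-\nu_l)a_l$. Hence $\nu=\nu'$.
\end{proof}

\begin{Example}
Let $\Gamma=\ZZ^N$ with $N\ge5$, and let $k=\binom N5$. Every multiple of a
coordinate $5$-torus is represented by a map from $T^5$, which has ten
$2$-handles. So Theorem~\ref{thm:coker} holds with $m=10\binom N5$. In
particular, every closed psc spin $4$-manifold with fundamental group $\ZZ^5$ has
infinitely many concordance classes of psc metrics after ten stabilizations.
\end{Example}

\begin{Remark}
By exactness, \eqref{kernel} says that $[Z_{\nu'}]-[Z_\nu]-u_*w$ is represented
by a psc manifold. The recent preprint \cite{OpenAI} states that the fundamental
class of every closed oriented psc manifold vanishes in the rational homology of
its fundamental group. Granting that result, the assumption on the assembly map
can be dropped from Theorem~\ref{thm:coker}. Theorems~\ref{thm:moduli}
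and~\ref{thm:undecidable} use neither that result nor that assumption.
\end{Remark}

\begin{Remark}
We do not claim that the metrics of Theorem~\ref{thm:coker} are distinct in the
moduli space, or that $37$ is optimal. Our method needs an infinite fundamental
group, so it says nothing about simply connected $4$-manifolds.
\end{Remark}

\section{The decision problem}\label{sec:decide}

We need the following refinement of the surgery theorem, due to Chernysh
\cite{Chernysh}; see \cite{EF} for a full account. Let $P$ be a closed manifold
of dimension $n\ge4$, and let $e$ be an embedding of finitely many copies of
$S^1\times D^{n-1}$ into $P$. Call a metric \emph{standard} if its pull-back
under $e$ is the product of a fixed metric on $S^1$ with a fixed torpedo metric.
Then the inclusion of the standard psc metrics into $\mathcal R^+(P)$ is a weak
homotopy equivalence.

A standard metric determines a psc metric on the surgered manifold $P_e$: insert
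on $D^2\times S^{n-2}$ the product of a torpedo metric and a round metric. So
surgery gives a well-defined map
$\pi_0\mathcal R^+(P)\to\pi_0\mathcal R^+(P_e)$. The extension over the trace of
the surgery can be chosen to end in this isotopy class \cite{Walsh}.

We make this choice in the last step of Proposition~\ref{prop:realize}, starting
from a fixed connected sum metric $h_P$ on $P=M\#N$. For fixed $(H,h_N)$, the
component of $g_x$ in $\Mod(M_m)$ then \emph{depends only on the homomorphism}
$\varphi$. Indeed, $\varphi$ determines the homotopy classes of the circles $c_l$
in $P$, and hence their isotopy class. The spin structure determines their
framings. We write $g_\varphi$ for this metric.

By the Nash--Tognoli theorem, we may realize $P$ and $X=M_m$ as non-singular real
algebraic sets defined over the real algebraic numbers. Since psc is an open
condition, we may also take $h_P$ to be polynomial.

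\begin{Lemma}\label{lem:effective}
Fix $(M,g)$ and $(H,h_N)$. There is an algorithm which, given words in the
generators of $\Gamma$ that define a homomorphism $\varphi\colon\pi_1(H)\to\Gamma$,
returns a polynomial psc metric on $X$ in the same component of $\Mod(X)$ as
$g_\varphi$.
\end{Lemma}

\begin{proof}
We search through finite data. As maps into $P$ or $X$ we use rational polynomial
maps followed by the nearest point retraction. These can be enumerated, and they
are $C^\infty$-dense. We take the torpedo metrics and all cut-off functions to be
computable together with their derivatives. We look for the following four items.

\smallskip
(a) An orientation-preserving embedding $e$ of $r$ copies of $S^1\times D^{n-1}$
into $P$ that is framed isotopic to the circles $c_l$. It suffices to prescribe
the free homotopy classes of the associated loops in the oriented frame bundle of
$P$. The spin structure identifies the fundamental group of that bundle with
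$\pi_1(P)\times\ZZ/2$. So the required classes are read off from the given words,
and a homotopy can be found by search.

(b) A polygonal path of psc metrics $h_P=h^0,h^1,\dots,h^s,h'$, where the $h^l$
are polynomial and
\[
h'=\chi\,e_*h_{\mathrm{std}}+(1-\chi)\,h^s.
\]
Here $h_{\mathrm{std}}$ is the standard metric, and $\chi$ is a fixed cut-off
function on the tubes that equals one on the part used for surgery. This gives
the surgered metric $h''$ on $P_e$ explicitly. Using two charts and cut-off
functions, we embed $P_e$ in a Euclidean space.

(c) A diffeomorphism $F\colon P_e\to X$.

(d) A polynomial metric $\gamma$ on $X$ such that the segment from $h''$ to
$F^*\gamma$ consists of psc metrics.

\smallskip
Being an embedding, being a diffeomorphism, and having psc along a segment are
open conditions on finitely many derivatives over a compact set. When one of them
holds, a computation on a fine enough grid confirms it in finite time.

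Smooth solutions exist: for (b) by Chernysh's theorem, and for (c) by
Proposition~\ref{prop:realize}. By density, there are solutions among our finite
data. So the search stops, and we return $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Let $S\subset\{1,2,\dots\}$ be recursively enumerable but not recursive. Consider
the recursively presented group with generators $v_l$, $l\ge1$, and relations
$v_l^2=1$ for all $l$ and $v_l=1$ for $l\in S$. It embeds in a two-generator
recursively presented group, by explicit words. By Higman's theorem
\cite{Higman}, that group embeds in a finitely presented group $G$. We obtain a
computable sequence of words $w_l\in G$ such that $w_l^2=1$ for all $l$, and
$w_l=1$ exactly when $l\in S$. Put $w_0=1$.

Let $d=n-3$, $\Gamma=G\times\ZZ^d$ and $M=M^\Gamma$. Let
$\iota_l\colon\ZZ/2\to G$ send the generator to $w_l$. The classes
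\[
x_l=(\iota_l)_*y_2\times T^d\in\Rel_{n+1}(\Gamma)
\]
are all represented by $W=V_2\times T^d$. Fix a handle decomposition of $W$, say
with $m$ handles of index two, and fix $(H,h_N)$. The homomorphisms
$\varphi_l\colon\pi_1(H)\to\Gamma$ are given by computable words. So
Lemma~\ref{lem:effective} produces a computable sequence of polynomial psc
metrics $\gamma_l$ on $X=M_m$. We claim that $\gamma_l$ and $\gamma_0$ lie in the
same component of $\Mod(X)$ if and only if $l\in S$. This proves the theorem.

If $l\in S$, then $\varphi_l=\varphi_0$, and the two components agree.

Conversely, suppose that $g_{\varphi_l}$ is isotopic to $f^*g_{\varphi_0}$ for a
diffeomorphism $f$. Recall that $[X,g_{\varphi_l}]=\partial x_l$. We have
$\partial x_0=0$, because $\iota_0$ is trivial and $\partial V_2$ bounds a psc
spin manifold. So $(X,g_{\varphi_0})$ has a psc spin null-bordism $Z\to B\Gamma$.

Using $f$, we regard $Z$ as a psc null-bordism of $(X,g_{\varphi_l})$, possibly
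with the wrong reference map and spin structure. We correct the reference map by
an automorphism of $\Gamma$. We correct the orientation by reversing $Z$ if
necessary. We correct the spin structure by a class in
$H^1(B\Gamma;\ZZ/2)\cong H^1(X;\ZZ/2)$, pulled back to $Z$. Hence
$\partial x_l=0$, and $\sigma(x_l)=0$ by Lemma~\ref{lem:sigma}.

If $l\notin S$, then $\iota_l$ is injective, and the same lemma gives
$\sigma(x_l)=\rho_2\ne0$. Therefore $l\in S$.
\end{proof}

\end{document}
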